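\documentclass{amsart}
\usepackage{amssymb}
\DeclareFontEncoding{OT2}{}{}
\newcommand{\Sha}{{\mbox{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont Sh}}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bx}{{\mathbf x}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PIC}{\bf Pic}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\diw}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
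\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Genus and index of locally solvable curves]{The genus and index of everywhere locally solvable curves over a fixed number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The index of a curve of genus $g$ divides $2g-2$. We show that over any number field there is an everywhere locally solvable curve of genus $g$ and index $n$ whenever $n$ divides $2g-2$ and $g \ge n(\log 3n)^c$, where $c$ is an absolute constant. This accounts for $100\%$ of the pairs $(g,n)$ allowed by the divisibility. The proof is a descent on divisors of arbitrary degree. It uses curves of genus $(\log 3n)^{O(1)}$ with a rational divisor class of order $n$, which we construct from lattice polygons.
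\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a number field and $X/k$ a curve of genus $g$ with Jacobian $J$. The {\em index} of $X$ is the least positive degree of a $k$-rational divisor. It divides $2g-2$, the degree of a canonical divisor. If $X$ has points over every completion of $k$, then the torsor $\calX=\PIC^1(X)$ represents an element of the Shafarevich--Tate group $\Sha(J/k)$, and the index is the order of this element. The index then measures how badly the Hasse principle fails for divisors of degree $1$. We consider the problem of deciding which pairs $(g,n)$ occur as the genus and index of such a curve, the field $k$ being given in advance.

Without the local hypothesis the problem goes back to Lang and Tate \cite{LangTate}. Clark \cite{Clark} constructed genus one curves of every index over every number field, but the index of these curves has a local explanation. Clark--Sharif \cite{ClarkSharif} obtained locally solvable genus one curves of any index, and Sharif \cite{Sharif} obtained curves of higher genus with prescribed period and index, in both cases over a field depending on the invariants. For locally solvable curves over a fixed field the literature deals mostly with small indices. Bhargava--Gross--Wang \cite{BGW} proved that a positive proportion of locally solvable hyperelliptic curves of any genus have index $2$ (see \cite{BSW} for fields other than $\Q$). Creutz \cite{Creutz} gave a descent on $\PIC^1$ for cyclic covers of the line, with an example of genus $4$ and index $3$, and Bruin--Creutz \cite{BruinCreutz} gave plane quartics whose index exceeds all of their local indices. For general $n$ the natural candidates are smooth plane curves of degree $n$ and curves $y^n=f(x)$ with $f$ separable of degree divisible by $n$. All of these have genus at least $(n-1)(n-2)/2$.

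We show that the condition $n \mid 2g-2$ is sufficient as soon as $g/n$ exceeds a fixed power of $\log 3n$ (Theorem \ref{mainthm}). In particular the least genus $g\ge 2$ in which index $n$ occurs is $n^{1+o(1)}$, and almost all admissible pairs occur (Corollary \ref{maincor}). Our curves are cyclic covers of degree $n$, with little or no ramification, of a curve of much smaller genus. So we need Jacobians of very small dimension with a rational point of order $n$. The hyperelliptic families of Flynn \cite{Flynn} and Lepr\'evost \cite{Leprevost} have torsion of order linear or quadratic in the genus. We construct a pencil of curves of genus $(\log 3n)^{O(1)}$ with a divisor class of order $n$. We then take a curve which covers two members of the pencil, degenerating at two different primes, and arrange that a power residue symbol between these primes obstructs divisors of degree not divisible by $n$. Twists of $\mu_p$-covers attached to rational torsion points were used by Flynn--Shnidman \cite{FlynnShnidman} to produce elements of Shafarevich--Tate groups.

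Our result does not decide the range $g<n(\log 3n)^c$, and we have not tried to compute $c$. This range includes $g=1$, where the problem is to find an element of order $n$ in the Shafarevich--Tate group of an elliptic curve over $k$. Over $\Q$ it is not even known that this can be done for infinitely many primes $n$ (see \cite{FF}).

\subsection{Notation}
We fix a number field $k$ and an integer $n\ge 2$. A quantity is {\em small} if its absolute value is at most $(\log 3n)^{c}$ for some absolute constant $c$. Sums and products of boundedly many small quantities are small. Curves are smooth, projective and geometrically integral, unless they are given as affine curves. A curve over $k$ is {\em everywhere locally solvable} if it has a point over every completion $k_v$.

For a finite set $S$ of places containing the archimedean ones, $k(S,n)$ denotes the group of $\gamma\in k^\times$ with $n \mid \ord_v(\gamma)$ for all $v\notin S$. It is finite modulo $k^{\times n}$. If $\nu$ is a discrete valuation, a {\em $1$-unit} is an element $e$ with $\nu(e-1)>0$. In a complete field whose residue characteristic does not divide $n$, every $1$-unit is an $n$-th power.

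For $u,u'\in\Z^2$ we write $[u,u']$ for their determinant. For $u=(i,j)$ we set $\bx^u=x^iy^j$.

\section{The index and its image in $\Sha$}
\label{IndexSha}

Suppose that $X/k$ is everywhere locally solvable. By the Hasse principle for $\Br(k)$, every $k$-rational divisor class on $X$ contains a $k$-rational divisor. This is why the order of $\calX$ in $\Sha(J/k)$ equals the index.

\begin{Theorem}
\label{mainthm}
There is an absolute constant $c$ with the following property. Let $k$ be a number field, and let $n\ge2$ and $g$ be integers such that
\[ n \mid 2g-2 \qquad\text{and}\qquad g\ge n(\log 3n)^c\,.\]
Then there is an everywhere locally solvable curve $X/k$ of genus $g$ and index $n$. Moreover, $\calX$ generates a direct summand of $\Sha(J/k)$ isomorphic to $\Z/n$.
\end{Theorem}

The theorem follows by applying the criterion of Proposition \ref{criterion} to the curves of Proposition \ref{final}.

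\begin{Corollary}
\label{maincor}
The least $g\ge2$ for which there is an everywhere locally solvable curve over $k$ of genus $g$ and index $n$ is $n^{1+o(1)}$. Among the pairs $(g,n)$ with $2\le g\le G$ and $n\mid 2g-2$, the proportion which are not the genus and index of such a curve is $O(\log\log G/\log G)$.
\end{Corollary}

\begin{proof}
The first statement follows from the theorem and the inequality $n\le 2g-2$. For the second, the number of pairs has order of magnitude $G\log G$, and those with $n=1$ certainly occur. Any pair which does not occur has $j=(2g-2)/n\le 2(\log 6G)^c$. Each $j$ arises from at most $2G/j$ pairs, so there are $O(G\log\log G)$ of these.
\end{proof}

To bound the index from below we evaluate a function whose divisor is a multiple of $n$ on divisors of all degrees, and compare its global and local values. This is the technique used for cyclic covers of the line in \cite{Creutz}. The local conditions we need are the following.

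\begin{Definition}
\label{datum}
An {\em obstruction datum} on a curve $X/k$ consists of a function $w\in k(X)^\times$ with $\diw(w)$ divisible by $n$, a finite set of places $S$ containing the archimedean places and those dividing $n$, and distinct primes $\fl=(l)$ and $\fq$ outside $S$, subject to two conditions.
\begin{enumerate}
\item $k(S,n)\subset k_\fq^{\times n}$, and $l$ has order $n$ in $k_\fq^\times/k_\fq^{\times n}$.
\item There is a dense open $X^\circ\subset X$, on which $w$ is invertible, such that for every $v\notin S$, every finite extension $K/k_v$ and every $P\in X^\circ(K)$, the norm $\gamma=N_{K/k_v}(w(P))$ satisfies
\[
\begin{cases}
\ord_v(\gamma)\equiv 0 \bmod n & \text{if } v\ne\fl,\fq\,,\\
\ord_v(\gamma)\equiv [K:k_v] \bmod n & \text{if } v=\fl\,,\\
\gamma\in k_v^{\times n} & \text{if } v=\fq\,.
\end{cases}
\]
\end{enumerate}
\end{Definition}

\begin{Proposition}
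\label{criterion}
Suppose $X/k$ is everywhere locally solvable, has a $k$-rational divisor of degree $n$, and admits an obstruction datum. Then $X$ has index $n$, and $\calX$ generates a direct summand of $\Sha(J/k)$ of order $n$.
\end{Proposition}

\begin{proof}
Suppose $\gamma\in k^\times$ and $m\in\Z$ satisfy
\begin{equation}
\label{globalcond}
\gamma l^{-m}\in k(S,n)\qquad\text{and}\qquad \gamma\in k_\fq^{\times n}\,.
\end{equation}
Then $n\mid m$ by condition (1). If $P$ is a closed point of $X^\circ$, condition (2) shows that (\ref{globalcond}) holds for $\gamma=N_{k(P)/k}(w(P))$ and $m=\deg P$. Every divisor is linearly equivalent to one supported on $X^\circ$, so the index is $n$.

For the second statement, take the quotient of the id\`ele class group by $n$-th powers, by $k_v^\times$ for $v\in S$, and by the local units at all $v\notin S\cup\{\fq\}$. This is a finite group killed by $n$. If the $m$-th power of a uniformizer at $\fl$ is trivial in it, then (\ref{globalcond}) has a solution. So this uniformizer has order $n$, and there is a character $\chi$ of the quotient, with values in $\frac1n\Z/\Z$, which sends it to $1/n$.

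View $\chi$ as a Galois character. The cyclic algebra $\mathcal A=(\chi,w)$ lies in $\Br(X)$. Up to sign, its class in $\HH^1(k,\Pic X_{\bar k})$ comes from the cup product $\beta\in\HH^1(k,J)[n]$ of $\chi$ with the point $\frac1n\diw(w)\in J(k)[n]$. The invariant of $\mathcal A$ at a closed point $P$ of $X^\circ_{k_v}$ is $\chi_v(N_{k_v(P)/k_v}w(P))$. By (2) this equals $\deg(P)/n$ if $v=\fl$ and $0$ otherwise. In particular $\mathcal A$ pairs trivially with local divisors of degree $0$. The evaluation pairing induces the perfect Tate pairing between $J(k_v)$ and $\HH^1(k_v,J)$ at finite places \cite{Lichtenbaum}, and $\chi_v=0$ at infinite places. Hence $\beta\in\Sha(J/k)$.

Manin's formula \cite[Section 6.2]{SkoBook} states that the Cassels--Tate pairing $\langle\calX,\beta\rangle$ equals $\pm\sum_v\inv_v\mathcal A(P_v)$ for any adelic point $(P_v)$ of $X$. This sum is $\pm1/n$. So $\langle\,\cdot\,,\beta\rangle:\Sha(J/k)\to\frac1n\Z/\Z$ splits off the subgroup generated by $\calX$.
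\end{proof}

To check local solvability we use a standard lemma from the fibration method (compare \cite{SkoFib}).

\begin{Lemma}
\label{fibration}
Let $\calB$ be an open subscheme of an affine space over $\Z$, and let $U\to\calB_k$ be a smooth morphism of $k$-varieties. Suppose the fiber over every point of the scheme $\calB_k$ contains a geometrically integral open subscheme. Then, for all but finitely many $v$, every point of $\calB(\mathcal O_v)$ lifts to $U(k_v)$.
\end{Lemma}

\begin{proof}
By noetherian induction $\calB_k$ is a finite union of locally closed subvarieties, over each of which $U$ has an open subscheme with geometrically integral fibers. These data, and the smoothness of the morphism, spread out over a ring of $S$-integers. By the Lang--Weil estimate every fiber over a sufficiently large residue field has a point. Now apply Hensel's lemma.
\end{proof}

\section{Symmetric lattice polygons}
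\label{Polygons}

\subsection{The area of the polar}
By a {\em polygon} we mean a convex polygon $\Pi=-\Pi$ with vertices in $\Z^2$. Number the $2r$ vertices counterclockwise as $u_j$, with $j\in\Z$ and $u_{j+r}=-u_j$. The {\em size} of $\Pi$ is the largest absolute value of a coordinate of a vertex. Set
\[ a_j=u_j-u_{j-1}\,,\qquad \Delta_j=[u_{j-1},u_j]=[u_{j-1},a_j]=[u_j,a_j]>0\,.\]
Taking determinants with $u_j$ and with $a_{j+1}$ shows that
\begin{equation}
\label{polaredge}
\frac{a_j}{\Delta_j}-\frac{a_{j+1}}{\Delta_{j+1}}=\frac{[a_j,a_{j+1}]}{\Delta_j\Delta_{j+1}}\,u_j\,.
\end{equation}
Up to a rotation, the points $a_j/\Delta_j$ are the vertices of the polar of $\Pi$. The area of the polar is therefore
\[ A(\Pi)=\sum_{j=1}^r\frac{[a_j,a_{j+1}]}{\Delta_j\Delta_{j+1}}\,.\]

\begin{Definition}
A polygon is {\em $n$-good} if every $\Delta_j$ is prime to $n$ and $A(\Pi)\equiv0\bmod n$.
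\end{Definition}

\begin{Proposition}
\label{goodpolygon}
There is an $n$-good polygon of small size.
\end{Proposition}

We will start from a polygon with many edges and correct its area modulo $n$ by adding vertices. The effect of one such correction is as follows.

\begin{Lemma}
\label{insert}
Let $u=\beta u_{j-1}+\alpha u_j\in\Z^2$ with $\alpha,\beta>0$. Suppose that adding $\pm u$ to the vertices of $\Pi$ gives the set of vertices of a polygon $\Pi'$ with $2r+2$ vertices. Then the new edges have determinants $\alpha\Delta_j$ and $\beta\Delta_j$, and
\[ A(\Pi')=A(\Pi)-\frac{(\alpha+\beta-1)^2}{\alpha\beta\Delta_j}\,.\]
\end{Lemma}

\begin{proof}
The determinants are immediate. The vertex $p=a_j/\Delta_j$ of the polar is replaced by the two vertices
\[ p+\frac{\alpha+\beta-1}{\alpha\Delta_j}u_{j-1}\qquad\text{and}\qquad p-\frac{\alpha+\beta-1}{\beta\Delta_j}u_j\,.\]
By (\ref{polaredge}) these lie on the two edges through $p$. So the polar loses a triangle of area $(\alpha+\beta-1)^2/(2\alpha\beta\Delta_j)$ at each of $\pm p$.
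\end{proof}

\subsection{Sums of reciprocals modulo $n$}

\begin{Lemma}
\label{sieve}
There is a small integer $\Lambda$ with the following property. Suppose that for each prime $p\mid n$ at most $\min(2,p-1)$ residue classes modulo $p$ are forbidden. Then among any $\Lambda$ consecutive integers there is one lying in no forbidden class.
\end{Lemma}

\begin{proof}
By the fundamental lemma of the sieve in dimension $2$ \cite[Chapter 2]{HR}, there are absolute constants $s,c_0>0$ such that, for $y\ge2$ and $\Lambda\ge y^s$, at least $c_0\Lambda/(\log y)^2$ of the integers avoid the forbidden classes for all $p\le y$. The primes $p>y$ dividing $n$ remove at most $2(\Lambda/y+1)\log_2n$ more. Take for $y$ a sufficiently large fixed power of $\log 3n$.
\end{proof}

The next lemma is a relative of Croot's results \cite{Croot} on representing residues as sums of reciprocals of small integers.

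\begin{Lemma}
\label{sumset}
There are small integers $Z$ and $r\ge3$, and a set of integers $0<z<Z$ with $z(Z-z)$ prime to $n$, with the following property. Let $\calR\subset\Z/n$ consist of $0$ and the residues $1/(z(Z-z))$. Then $\kappa_1\calR+\dots+\kappa_r\calR=\Z/n$ for any units $\kappa_1,\dots,\kappa_r$ of $\Z/n$.
\end{Lemma}

\begin{proof}
Let $p_1<\dots<p_s$ be the first $s=\lceil\log_2n\rceil$ primes not dividing $n$. These are small. Set $Z=2\Lambda p_s$. For each $i$, Lemma \ref{sieve} gives a multiple $z_i$ of $p_i$, with $0<z_i\le\Lambda p_i$, such that $e_i=z_i(Z-z_i)$ is prime to $n$. (As $Z$ is even, only one class is forbidden modulo $2$.)

The least common multiple $Q$ of the $e_i$ is prime to $n$ and at least $2^s\ge n$. So every residue has the form $j/Q$ with $0\le j<Q$. The fractions $1/e_i$ generate $\frac1Q\Z$, so we may write $j/Q=\sum_i b_i/e_i-b$ with integers $0\le b_i<e_i$ and $0\le b<s$. Hence every residue is a sum of at most $\Gamma=sZ^2$ elements of $\pm\calR$. The same then holds for $\pm\kappa\calR$, for any unit $\kappa$.

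Let $V\subset\Z/n$ be nonempty with $|V|\le n/2$. The function $\gamma\mapsto|(V+\gamma)\setminus V|$ is even and subadditive, and its average is at least $|V|/2$. So it is at least $|V|/(2\Gamma)$ at some element of $\kappa\calR$. Since $0\in\calR$, this gives $|V+\kappa\calR|\ge(1+\frac1{2\Gamma})|V|$. It follows that the sum of any $\lceil4\Gamma\log n\rceil$ of the sets $\kappa_j\calR$ has more than $n/2$ elements. The sum of two sets of that size is $\Z/n$, so we may take $r=2\lceil4\Gamma\log n\rceil$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{goodpolygon}]
Take $Z$, $r$ and $\calR$ from Lemma \ref{sumset}. We first find a polygon $\Pi_0$ of small size with $2r$ vertices $v_j$ such that every $\Delta'_j=[v_{j-1},v_j]$ is prime to $n$.

Any square of $\Lambda\times\Lambda$ lattice points contains a point avoiding two prescribed lines through the origin modulo each $p\mid n$. To see this, apply Lemma \ref{sieve} to the two coordinates in turn. For odd $p$, require the first coordinate to be nonzero, which leaves at most two forbidden values for the second. For $p=2$, prescribe both coordinates. Now let $\rho$ be a large absolute multiple of $\Lambda r^2$. Choose $v_0,\dots,v_{r-1}$ in turn, with $v_j$ within $2\Lambda$ of $\rho(\cos\frac{\pi j}r,\sin\frac{\pi j}r)$. Modulo each $p\mid n$ we require that $v_0$ is nonzero, that $v_j$ avoids the line spanned by $v_{j-1}$, and that $v_{r-1}$ also avoids the line spanned by $v_0$. The directions of the edges differ from those of the regular $2r$-gon by $O(\Lambda r/\rho)$, so the points $\pm v_j$ are the vertices of a polygon $\Pi_0$ as required.

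By Lemma \ref{sieve} there is a small integer $m$, exceeding a large absolute multiple of $\rho^2Z$, such that $m$ and $L=mZ-1$ are prime to $n$. For each $j=1,\dots,r$ we either leave the $j$-th edge of $L\Pi_0$ alone, or we choose $z$ as in Lemma \ref{sumset} and add the vertices
\[ \pm m\bigl(zv_{j-1}+(Z-z)v_j\bigr)\,.\]
Any such choices give a polygon $\Pi$ of small size. Indeed, after dividing by $L$, each new vertex is $1+1/L$ times an interior point of an edge of $\Pi_0$. So the vertices remain in cyclic order about the origin, and the boundary turns left at each new vertex. At an old vertex the determinant of the two adjacent edge vectors is at least $Z^{-2}-O(\rho^2/L)$, which is positive.

By Lemma \ref{insert} the determinants of the edges of $\Pi$ have the form $L^2\Delta'_j$, $Lmz\Delta'_j$ or $Lm(Z-z)\Delta'_j$. All of these are prime to $n$. The same lemma gives
\[ L^2A(\Pi)\equiv A(\Pi_0)-\sum_{j=1}^r\frac{\gamma_j}{m^2\Delta'_j}\pmod n\,,\]
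where $\gamma_j=0$ or $\gamma_j=1/(z(Z-z))$ according to the choice made for $j$. The $\gamma_j\in\calR$ are arbitrary, so by Lemma \ref{sumset} we can make the right hand side vanish.
\end{proof}

\section{A pencil with a divisor class of order $n$}
\label{Pencil}

\subsection{The functions $\Phi$ and $w$}
Fix an $n$-good polygon $\Pi$ of small size. The action of $\operatorname{SL}_2(\Z)$ preserves $n$-good polygons. A matrix with small entries makes one edge vertical, and a further shear $(i,j)\mapsto(i,j+si)$ with $0\le s\le r$ ensures that no edge is horizontal. We assume this has been done, and write $E$ for the size of $\Pi$, which is still small. Number the vertices so that $a_1=(0,-m_0)$ is the left vertical edge. Let $-W$ be the first coordinate of $u_0$, and let $(I,H)$ be the highest vertex.

Define elements $c_j\in\Z/n$ and $b_j\in(\Z/n)^2$ by
\[ c_1=0\,,\qquad c_{j+1}=c_j+\frac{[a_j,a_{j+1}]}{\Delta_j\Delta_{j+1}}\,,\qquad b_j=c_ju_j+\frac{a_j}{\Delta_j}\,.\]
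Since $\Pi$ is $n$-good, $c_{j+r}=c_j$. From (\ref{polaredge}) we obtain
\begin{equation}
\label{brel}
b_{j-1}-c_ju_{j-1}\equiv \frac{a_j}{\Delta_j}\,,\qquad b_j-b_{j-1}\equiv c_ja_j\,,\qquad [u_j,b_j]\equiv1 \pmod n\,.
\end{equation}
Lift the $c_j$ to integers, keeping $c_1=0$ and $c_{j+r}=c_j$. Lift the $b_j$ to $\Z^2$ so that $b_j-b_{j-1}=c_ja_j$. Now set
\[ \Phi=\pm\bx^{u_0}\prod_{i=1}^r(1-\bx^{a_i})\,,\qquad w=\bx^{b_0}\prod_{i=1}^r(1-\bx^{a_i})^{c_i}\,,\]
choosing the sign so that $x^Iy^H$ has coefficient $1$ in $\Phi$. As a Laurent polynomial in $y$, the extreme terms of $\Phi$ are $x^Iy^H$ and $\pm x^{-I}y^{-H}$. The identity $1-\bx^{a}=-\bx^a(1-\bx^{-a})$ gives, for every $j$,
\begin{equation}
\label{rotate}
\Phi=\pm\bx^{u_{j-1}}\prod_{i=j}^{j+r-1}(1-\bx^{a_i})\,,\qquad w=\pm\bx^{b_{j-1}}\prod_{i=j}^{j+r-1}(1-\bx^{a_i})^{c_i}\,.
\end{equation}

\subsection{Local values of $w$}
We study $w$ on the affine curve $\Phi=t$ in $\G_m^2$, first when $t$ is a unit and then when $t$ is large.

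\begin{Lemma}
\label{unitcase}
Let $K$ be a field with a discrete valuation $\nu$. Let $x,y\in K^\times$, and suppose that $t=\Phi(x,y)$ is a unit.
\begin{enumerate}
\item If $x$ and $y$ are units, then so are $w$ and all of the $1-\bx^{a_i}$.
\item Otherwise $w$ is the product of a sign, a power of $t$, an $n$-th power and a $1$-unit.
\item If $\nu(x)>0=\nu(y)$, then $w$ is the product of an $n$-th power and a $1$-unit.
\end{enumerate}
In all cases $n\mid\nu(w)$.
\end{Lemma}

\begin{proof}
In case (1) the factors $1-\bx^{a_i}$ are integral and their product is a unit. Otherwise $u\mapsto\nu(\bx^u)$ is a nonzero linear form. So there is a $j$ such that $\nu(\bx^{a_j})\ge0$ and $\nu(\bx^{a_i})>0$ for $j<i<j+r$. Since $a_j+\dots+a_{j+r-1}=-2u_{j-1}$, we have $\nu(\bx^{u_{j-1}})<0$. As $t$ is a unit, (\ref{rotate}) forces $\bx^{a_j}$ to be a $1$-unit. It also shows that $w/t^{c_j}$ is the product of $\pm\bx^{b_{j-1}-c_ju_{j-1}}$ and a $1$-unit. By (\ref{brel}) this exponent is congruent modulo $n$ to a multiple of $a_j$, which proves (2). In case (3) we have $j=1$, where $c_1=0$ and there is no sign.
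\end{proof}

\begin{Lemma}
\label{largecase}
Let $K$ be complete for a normalized discrete valuation $\nu$, with residue characteristic not dividing $nH$. Let $t=\tau^H$, where $\tau\in K$ and $\nu(\tau)<-4nE^2$.
\begin{enumerate}
\item Every class in $K^\times/K^{\times n}$ is represented by $w(x,y)$ for some solution $x,y\in K^\times$ of $\Phi=t$ with $\nu(x)>0$ and $\partial\Phi/\partial y\ne0$.
\item If $x\in K$ is a unit, then every root $y$ of $\Phi(x,y)=t$ lies in an unramified extension of $K$, and $\nu(w(x,y))$ is a multiple of $\nu(\tau)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), use (\ref{rotate}) with $u_{j-1}=(I,H)$. All of the edges $a_i$ appearing there have negative second coordinate. Put $x=\xi^H$ and $y=\tau\xi^{-I}\eta$, where $0<\nu(\xi)\le n$ and $\eta$ is a unit. The bound on $\nu(\tau)$ gives $\nu(\bx^{a_i})>0$ for these edges. So the equation $\Phi/t=1$ reduces to $\eta^H=1$, and by Hensel's lemma it has a simple root $\eta$ which is a $1$-unit. Write $b_{j-1}=(b',b'')$. Up to a $1$-unit we have $w=\pm\tau^{b''}\xi^{Hb'-Ib''}$, with a sign independent of $\xi$. The exponent of $\xi$ is $-[u_{j-1},b_{j-1}]\equiv-1\bmod n$, and $\xi$ can be taken in any class.

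For (2), substitute $y=\tau\eta$ and $y=(\tau\eta)^{-1}$. The equation $\Phi/t=1$ reduces to $x^I\eta^H=1$ and $\pm x^{-I}\eta^H=1$, respectively. This accounts for all $2H$ roots, so they are unramified and have $\nu(y)=\pm\nu(\tau)$. No edge is horizontal, so each $\nu(\bx^{a_i})$ is a nonzero multiple of $\nu(\tau)$. The claim about $w$ follows.
\end{proof}

\subsection{The curves $C_t$}
The expression $x^W(\Phi-t)$ is a polynomial in $x$ and $y^{\pm1}$. At $x=0$ it equals $1-y^{-m_0}$, up to a sign and a power of $y$. So it has a simple zero in $y$ at $(0,1)$. Together with Lemma \ref{unitcase}(3), Hensel's lemma gives the following.

\begin{Lemma}
\label{cusp}
Let $K$ be complete for a discrete valuation $\nu$, with residue characteristic not dividing $nm_0$. If $t\in K$ is a unit and $x\in K^\times$ has $\nu(x)>0$, then $\Phi(x,y)=t$ has a simple root $y\in K$ which is a $1$-unit, and $w(x,y)\in K^{\times n}$. \qed
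\end{Lemma}

Let $F$ be a field of characteristic $0$ and $t\in F^\times$. The affine curve $x^W(\Phi-t)=0$ has a unique component through $(0,1)$. It is geometrically integral and has multiplicity one, and $x$ is nonconstant on it. Let $C_t/F$ be its smooth projective model. The equation has degree at most $2E$ in each variable. Hence $C_t$ has genus at most $4E^2$, and the map $x:C_t\to\PP^1$ has degree at most $2E$ and at most $12E^2$ branch points. Lemma \ref{unitcase}, applied at the places of the function field, shows that $\diw(w)$ is divisible by $n$ on $C_t$.

\begin{Proposition}
\label{generic}
There is a nonzero $\theta\in\Z[t]$ such that, for $t\in F^\times$ with $\theta(t)\ne0$, the affine curve $\Phi=t$ is geometrically integral and $w$ is not a $p$-th power in $\overline F(C_t)$ for any prime $p\mid n$.
\end{Proposition}

\begin{proof}
The assertion is that the affine curve $\Phi=t$, $z^n=w$ is geometrically integral. This is a constructible condition, so it suffices to check it for one transcendental $t$. The polynomial $x^W(\Phi-t)$ is irreducible over $\Q(t)$, being linear in $t$ with coprime coefficients. It has a smooth rational zero, so it is absolutely irreducible.

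Now take $K=\Q((\pi))$ and $t=\pi^{-HN}$ with $N>4nE^2$. Suppose $w$ is a $p$-th power in $\overline K(C_t)$. By Hilbert's Theorem 90, $w=\gamma f^p$ with $\gamma\in K^\times$ and $f\in K(C_t)$. Then $w$ is constant modulo $K^{\times p}$ on the smooth $K$-points of $\Phi=t$. This contradicts Lemma \ref{largecase}(1).
\end{proof}

\begin{Corollary}
There is a curve over $\Q$ of small genus whose Jacobian has a rational point of order $n$.
\end{Corollary}

\begin{proof}
Take the class of $\frac1n\diw(w)$ on $C_t$, for any $t\in\Q^\times$ with $\theta(t)\ne0$.
\end{proof}

\section{Coverings of a fiber product}
\label{Coverings}

\subsection{The curve $D$}
Choose a prime $d$ with $12E^2+2<d\le24E^2+4$, and set $\varphi(x)=x+x^d$. This polynomial has $d-1$ simple critical points, and their critical values are distinct. In particular $\varphi-b$ has at least $d-2$ simple roots for every $b$. For $t_1,t_2\in F^\times$ we consider the equations
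\begin{equation}
\label{Deq}
\Phi(x,y_1)=t_1\,,\qquad \Phi(\varphi(x),y_2)=t_2\,,
\end{equation}
and the functions $w_1=w(x,y_1)$ and $w_2=w(\varphi(x),y_2)$. Let $D^\circ$ be the smooth affine scheme defined by (\ref{Deq}), with $x$, $\varphi(x)$, $y_1$, $y_2$ and both values of $\partial\Phi/\partial y$ inverted.

\begin{Lemma}
\label{irreducible}
The fiber product of $\varphi\circ x:C_{t_1}\to\PP^1$ and $x:C_{t_2}\to\PP^1$ is geometrically integral. Let $D$ be its normalization. If $\theta(t_1)\ne0$ or $\theta(t_2)\ne0$, then $w_1/w_2$ is not a $p$-th power in $\overline F(D)$ for any prime $p\mid n$.
\end{Lemma}

\begin{proof}
We may assume that $F$ is algebraically closed. Put $x'=\varphi(x)$. Let $L_1$ be the Galois closure of $F(C_{t_1})(w_1^{1/n})$ over $F(x)$, and let $L_2$ be that of $F(C_{t_2})(w_2^{1/n})$ over $F(x')$. The Kummer extensions are unramified, so the sets of branch points $B_1$ and $B_2$ have at most $12E^2$ elements each. We claim that $L_1$ and $L_2$ are linearly disjoint over $F(x')$.

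The extension $F(x)/F(x')$ has prime degree and more than $|B_2|$ branch points. So it meets $L_2$ trivially, and $G=\Gal(L_2/F(x'))$ is also the group of $L_2(x)/F(x)$. Therefore $G_0=\Gal(L_1L_2/L_1)$ is a normal subgroup of $G$. For each $b\in B_2\setminus\{\infty\}$ there is a simple root of $\varphi-b$ outside $B_1$. An inertia group above this root acts trivially on $L_1$ and maps onto an inertia group of $G$ above $b$. So the fixed field of $G_0$ in $L_2$ is unramified over $\A^1$. It follows that $G_0=G$, which proves the claim.

The first statement is now clear. If $\theta(t_1)\ne0$, then $z^n-w_1$ remains irreducible over $F(C_{t_1})L_2$. This field contains $F(D)$, and $w_2$ is an $n$-th power in it. So $w_1/w_2$ is not a $p$-th power in $F(D)$. The other case is symmetric.
\end{proof}

The maps from $D$ to $C_{t_1}$ and $C_{t_2}$ have degrees at most $2E$ and $2Ed$. By Castelnuovo's inequality the genus of $D$ is small. Lemma \ref{cusp} gives a solution of (\ref{Deq}) over $F((x))$ at which $w_1$ and $w_2$ are $n$-th powers. So there is a point $O\in D(F)$ above $x=0$, and it lifts to an $F$-point of the unramified covering $z^n=w_1/w_2$. If $\theta(t_1)\theta(t_2)\ne0$, then $D^\circ$ is a dense open subset of $D$.

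\subsection{The primes $\fl$ and $\fq$}
\label{primes}
Let $\calB\subset\G_m^3$ be the scheme over $\Z$ of triples $(t_1,t_2,a)$ for which $\theta(t_1)$ and $\theta(t_2)$ do not both vanish. The coverings $z^n=aw_1/w_2$ of $D^\circ$ form a smooth family over $\calB_k$. By Lemma \ref{irreducible} it satisfies the hypothesis of Lemma \ref{fibration}. We make the following choices, in order.

\begin{enumerate}
\item Let $t_0$ be the $H$-th power of a positive integer, with $\theta(t_0)\ne0$. Let $S$ be a finite set containing the archimedean places, the exceptional places of Lemma \ref{fibration} for this family, and the primes dividing $2nHm_0(d-1)t_0\theta(t_0)$. Let $\fm$ be a modulus supported on $S$ such that elements congruent to $1$ modulo $\fm$ are $n$-th powers in $k_v$ for all $v\in S$.
\item Let $\fl=(l)\notin S$ be a principal prime with $l\equiv1\bmod\fm$. Let $N>4nE^2$ be a multiple of $n$ such that $t_1=t_0l^{-HN}$ is not a root of $\theta$.
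\item Let $S'$ be the finite set of $v\notin S\cup\{\fl\}$ with $\ord_v\theta(t_1)>0$. Let $N'$ be a positive common multiple of $N$ and the orders of the multiplicative groups of the residue fields at $S'$.
\item Let $M/k$ be the finite Galois extension generated by the ray class field modulo $\fm$, the $n$-th roots of the elements of $k(S,n)$, and the numbers $\xi$, $\eta$ and $w(\xi,\eta)^{1/n}$ for all solutions of
\[ \xi^{d-1}=-1\,,\qquad \Phi(\xi,\eta)=t_1\,.\]
\end{enumerate}

By Lemma \ref{largecase}(2), applied over the unramified extensions $k_\fl(\xi)$, the field $M$ is unramified at $\fl$. Hence $M(l^{1/n})/M$ is cyclic of degree $n$. By Chebotarev's theorem there are infinitely many primes $\fq$ of $k$ whose Frobenius in $\Gal(M(l^{1/n})/k)$ generates $\Gal(M(l^{1/n})/M)$. Such a prime splits completely in $M$. So it has a generator $q\equiv1\bmod\fm$, and it satisfies condition (1) of Definition \ref{datum}.

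\begin{enumerate}
\setcounter{enumi}{4}
\item Fix such a prime $\fq\notin S\cup S'\cup\{\fl\}$ for which $t_2=t_0q^{-HN'}$ is not a root of $\theta$.
\end{enumerate}

From now on $D/k$ is the curve attached to these values of $t_1$ and $t_2$.

\begin{Proposition}
\label{Ysolvable}
The covering $Y\to D$ defined by $z^n=(q/l)\,w_1/w_2$ is everywhere locally solvable.
\end{Proposition}

\begin{proof}
If $v\in S$, then $q/l\in k_v^{\times n}$, so $O$ lifts to $Y(k_v)$.

If $v\notin S\cup\{\fl,\fq\}$, then $t_1$, $t_2$ and $q/l$ are units at $v$. If $\theta(t_1)$ is not a unit, then $v\in S'$. In that case $t_2\equiv t_0\bmod v$, and so $\theta(t_2)$ is a unit. Thus $(t_1,t_2,q/l)\in\calB(\mathcal O_v)$, and $Y(k_v)\ne\emptyset$ by the choice of $S$.

If $v=\fl$, Lemma \ref{largecase}(1) gives a solution $(x,y_1)$ of the first equation in (\ref{Deq}) with $\ord_v(x)>0$ and $w_1\in(l/q)k_v^{\times n}$. Since $t_2$ is a unit, Lemma \ref{cusp} then gives $y_2$ with $w_2\in k_v^{\times n}$.

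If $v=\fq$, Lemma \ref{largecase}(1) gives a solution of $\Phi(x',y_2)=t_2$ with $\ord_v(x')>0$ and $w(x',y_2)\in(q/l)k_v^{\times n}$. By Hensel's lemma $x'=\varphi(x)$ for some $x$ with $\ord_v(x)>0$. Lemma \ref{cusp} then gives $y_1$ with $w_1\in k_v^{\times n}$.
\end{proof}

\begin{Lemma}
\label{localD}
Let $v\notin S$, let $K/k_v$ be a finite extension with normalized valuation $\nu$, and consider a point of $D^\circ(K)$.
\begin{enumerate}
\item If $v\ne\fl$, then $n\mid\nu(w_1)$.
\item If $v=\fl$, then $n\mid\nu(w_2)$.
\item If $v=\fq$, then either $w_1\in K^{\times n}$, or $\varphi(x)$ is a unit and $n\mid\nu(w_2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first two statements follow from Lemma \ref{unitcase}. Suppose $v=\fq$. If $\varphi(x)$ is a unit, then $n\mid\nu(w_2)$ by Lemma \ref{largecase}(2), since $n\mid N'$.

Suppose next that $\nu(x)\ne0$. Both $-1$ and $t_1$ lie in $k(S,n)$, so they are $n$-th powers in $k_\fq$. Hence $w_1\in K^{\times n}$ by Lemma \ref{unitcase}(2).

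In the remaining case $x$ is a unit and $\varphi(x)$ is not. Then $x$ is congruent to a root $\xi\in k_\fq$ of $\xi^{d-1}=-1$. The Laurent polynomials $\Phi(x,y)-t_1$ and $\Phi(\xi,y)-t_1$ in $y$ are integral and congruent, and their extreme coefficients are units. So $y_1$ is a unit congruent to a root $\eta$ of the second. By Lemma \ref{unitcase}(1), $w_1$ and $w(\xi,\eta)$ are congruent units. The latter is an $n$-th power because $\fq$ splits completely in $M$.
\end{proof}

\section{Curves of prescribed genus}
\label{Genus}

One can deduce from Lemma \ref{localD} that $Y$ already has index $n$. To obtain all larger genera we pass to a double cover of $D$. When $n$ is even we also allow some ramification, in order to reach the odd values of $(2g-2)/n$. Let $h$ be the genus of $D$. It is small, and it is positive because $Y\to D$ is unramified.

\begin{Proposition}
\label{final}
Suppose that $n\mid2g-2$ and $g>6hn$. Then there is an everywhere locally solvable curve $X/k$ of genus $g$ which has a $k$-rational divisor of degree $n$ and admits an obstruction datum.
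\end{Proposition}

\begin{proof}
If $(2g-2)/n$ is even, write it as $6h+2m-2$ and set $\delta=0$. If it is odd, then $n$ is even; write it as $8h+2m-1$ and set $\delta=n/2$. In both cases $m\ge2h$. By Riemann--Roch there are functions $G_1,G_2\in k(D)$ with polar divisors $(2h+1)[O]$ and $m[O]$. Choose $\varepsilon\in k^\times$ which is a unit and a nonsquare at $\fl$. For parameters $\alpha$ and $\beta$ set
\[ f_1=\alpha^2+G_1\,,\qquad f_2=\beta^2-\varepsilon G_2^2\,,\]
and define coverings $X\to D'\to D$ by
\begin{equation}
\label{Xeq}
D':\ s^2=\varepsilon+f_1f_2\,,\qquad\qquad X:\ z^n=\frac ql\cdot\frac{w_1}{w_2}\cdot f_1^{\delta}\,.
\end{equation}
Let $X^\circ$ be the part of $X$ above $D^\circ$ where $sf_1\ne0$.

We first show that $X$ is geometrically integral for all $\alpha$ and $\beta$ in any extension of $k$. The function $\varepsilon+f_1f_2$ has a pole of odd order $2h+1+2m$ at $O$, so $D'$ is geometrically integral. We must check that $u=f_1^\delta w_1/w_2$ is not geometrically a $p$-th power on $D'$, for any prime $p\mid n$. For odd $p$ this follows from Lemma \ref{irreducible}, since $p\mid\delta$ and $D'\to D$ has degree $2$. For $p=2$ we need that neither $u$ nor $u(\varepsilon+f_1f_2)$ is a square on $D$. If $\delta$ is even, the first is excluded by Lemma \ref{irreducible} and the second has odd order at $O$. If $\delta$ is odd, both have odd order at any zero of $f_1$ of odd order. Such a zero exists because $f_1$ has odd degree.

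Next we choose the parameters. The curves $X^\circ$ form a smooth family over the $(\alpha,\beta)$-plane, to which Lemma \ref{fibration} applies. Let $Q$ be a positive integer divisible by $\fq$ and by the exceptional primes of that lemma. Let $\Sigma$ consist of the archimedean places and the primes dividing $Q$. Take
\[ \alpha=Q^i+Q^{-i}\,,\qquad \beta=Q^j+Q^{-j}\,.\]
These are integral outside $\Sigma$, so $X(k_v)\ne\emptyset$ for $v\notin\Sigma$. At each $v\in\Sigma$ they tend to infinity with $i$ and $j$. By Proposition \ref{Ysolvable} we may fix points $P_v\in D^\circ(k_v)$, for $v\in\Sigma$, which lift to $Y(k_v)$. For large $i$ and $j$, both $f_1$ and $\varepsilon+f_1f_2$ take nonzero square values at $P_v$, so $P_v$ lifts to $X(k_v)$. Thus $X$ is everywhere locally solvable.

We impose two more conditions. The only pole of $G_1$ is a zero of $\varphi(x)$, so $G_1$ is integral over $k[\varphi(x)^{\pm1}]$. It is therefore bounded on the set of $\overline{k_\fq}$-points of $D$ at which $\varphi(x)$ is a unit. Taking $i$ large, we may assume that
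\begin{equation}
\label{qcond}
|f_1|_\fq=|\alpha|_\fq^2\quad\text{at all such points.}
\end{equation}
We also choose $i$ so that $-\alpha^2$ is not a critical value of $G_1$, and then $j$ so that $\beta^2$ is not a critical value of $\varepsilon G_2^2-\varepsilon/f_1$. Then the zeros of $f_1$ and of $\varepsilon+f_1f_2$ are simple.

Now $D'\to D$ has $2h+2m+2$ branch points, so $2g(D')-2=6h+2m-2$. If $\delta=0$, then $X\to D'$ is unramified. If $\delta=n/2$, it is ramified exactly above the $2(2h+1)$ zeros of $f_1$ on $D'$, and each of these contributes $n/2$ to the Riemann--Hurwitz formula. In both cases $X$ has genus $g$. The point of $D'$ above $O$ is rational, and its pullback to $X$ is a divisor of degree $n$.

It remains to show that $(w_1,S,\fl,\fq)$ is an obstruction datum. Condition (1) was arranged in Section \ref{primes}. For condition (2), let $K/k_v$ have normalized valuation $\nu$, ramification index $e$ and residue degree $f$. Let $P\in X^\circ(K)$ and $\gamma=N_{K/k_v}(w_1(P))$, so that $\ord_v(\gamma)=f\nu(w_1)$. For $v\ne\fl,\fq$ the condition follows from Lemma \ref{localD}(1).

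Suppose $v=\fl$. Lemma \ref{localD}(2) and (\ref{Xeq}) give $\nu(w_1)\equiv e-\delta\nu(f_1)\bmod n$. So it suffices to show that $f\nu(f_1)$ is even. If $f$ is odd, then $\varepsilon$ is not a square in the residue field of $K$. In that case both $f_2=\beta^2-\varepsilon G_2^2$ and $f_1f_2=s^2-\varepsilon$ have even valuation, and so does $f_1$.

Finally suppose $v=\fq$. If $w_1\in K^{\times n}$ there is nothing to prove. Otherwise Lemma \ref{localD} shows that $\varphi(x)$ is a unit and that $n$ divides both $\nu(w_1)$ and $\nu(w_2)$. By (\ref{qcond}), $\nu(f_1)$ is even. So (\ref{Xeq}) forces $n$ to divide $\nu(q)=e$. Up to an $n$-th power $w_1$ is a unit. The norm of a unit reduces to the $e$-th power of the norm of its residue, so $\gamma\in k_\fq^{\times n}$.
\end{proof}

Since $h$ is small, Propositions \ref{criterion} and \ref{final} together prove Theorem \ref{mainthm}.

\section{Examples}

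Apart from the bound on the genus, Sections \ref{Pencil}--\ref{Genus} apply to any $n$-good polygon. For particular $n$ one can find polygons much smaller than those of Proposition \ref{goodpolygon}.

\begin{Example}
The hexagon with vertices $u_0=(-1,0)$, $u_1=(-1,-1)$, $u_2=(0,-2)$ and their negatives is $7$-good. For all but finitely many $t\in\Q$, the equation
\[ -x^{-1}(1-y^{-1})(1-xy^{-1})(1-xy^2)=t \]
defines a curve of genus at most $3$ whose Jacobian has a rational point of order $7$.
\end{Example}

\begin{proof}
We have $(\Delta_1,\Delta_2,\Delta_3)=(1,2,2)$ and $A(\Pi)=\frac12+\frac34+\frac12=\frac74$. The hexagon has three interior lattice points, which bounds the genus. Modulo $7$ we find $(c_1,c_2,c_3)=(0,4,3)$ and $b_0=(0,-1)$, so
\[ w=y^{-1}(1-xy^{-1})^4(1-xy^2)^3\,.\]
At the six points at infinity corresponding to $a_1,\dots,a_6$, this function has orders $0,7,-7,-7,0,7$, as Lemma \ref{unitcase} predicts. Now apply Proposition \ref{generic}.
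\end{proof}

\begin{Example}
The hexagon with vertices $\pm(0,-2)$, $\pm(1,0)$ and $\pm(2,3)$ has edge determinants $2$, $3$ and $4$, and $A(\Pi)=\frac16+\frac5{12}+\frac38=\frac{23}{24}$. It has seven interior lattice points. So it gives a pencil of curves of genus at most $7$ with a rational divisor class of order $23$.
\end{Example}

\end{document}
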